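\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbA}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fz}{\mathfrak z}
\newcommand{\calF}{\mathcal F}
\newcommand{\calL}{\mathcal L}
\newcommand{\calN}{\mathcal N}
\newcommand{\calO}{\mathcal O}
\newcommand{\calR}{\mathcal R}
\newcommand{\calS}{\mathcal S}
\newcommand{\calX}{\mathcal X}
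\newcommand{\Xb}{\overline X}
\newcommand{\der}{\mathrm{der}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spl}{spl}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[The spectrum of a $p$-adic $G$-variety and Bernstein morphisms]{The spectrum of a $p$-adic $G$-variety, the moment map and Bernstein morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a $p$-adic field $F$, and let $X$ be an arbitrary $G$-variety. We show that the moment map of $X$ governs the action of the Bernstein center on test functions on $X(F)$. To every cuspidal support we attach a semisimple coadjoint orbit, its logarithm. The logarithms occurring on $X$ are exactly the split semisimple parts of elements of the moment image. This results from an orbit theorem, valid for every character of every algebraic subgroup. It gives a geometric criterion, necessary and sufficient, for one Bernstein center to be finite over another on test functions. We use it to construct Bernstein morphisms along every central divisor of every smooth $G$-variety, with no assumption of sphericity or of finite multiplicity.
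\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

\subsubsection{}

Let a complex reductive group $G$ act on a smooth variety $X$. The center of the enveloping algebra then acts on $X$ by differential operators. Their symbols are invariant polynomials on $\fg^*$, pulled back along the moment map $T^*X\to\fg^*$. The image of the moment map therefore controls the infinitesimal characters which occur on $X$. This is the starting point of Knop's theory (\cite{Kn1}, \cite{Kn2}), which applies to all $G$-varieties.

\subsubsection{}

Now let $G$ be defined over a $p$-adic field $F$, with $q$ elements in the residue field. Infinitesimal characters are replaced by cuspidal supports, and the center of the enveloping algebra by the Bernstein center. There are no symbols to take. Already on $F^\times$, the character $x\mapsto z^{\val(x)}$ is trivial near $1$, so its derivative knows nothing about $z$.

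We repair this by force. Fix a homomorphism $v:\bbC^\times\to F$ with $v(q)=0$, and declare the derivative of that character to be $v(z)$. The same rule attaches an element $d\theta\in\fh^*$ to a smooth character $\theta$ of any connected algebraic group $H$. Applied to the central character of the cuspidal support, it attaches a semisimple orbit $\nu(\pi)\subset\fg^*$ to every irreducible representation $\pi$ of $G$.

\subsubsection{}

Our first result (Theorem \ref{thm orbit}) is that these artificial derivatives obey the orbit method. For every connected algebraic subgroup $H\subset G$,
$$\Hom_H(\pi,\theta)\neq0\quad\Longrightarrow\quad\text{there is }\xi\in\fg^*\text{ with }\xi|_{\fh}=d\theta\text{ and }\xi_s\in\nu(\pi).$$
Here $\xi_s$ is the semisimple part of $\xi$. The nilpotent part is controlled by a wave front set.

For example, take $Sp_{2n}\subset GL_{2n}$ and $\theta=1$. The characteristic polynomial of an element of $\fh^\perp$ is a square. So the theorem recovers the fact that the Satake parameters of a distinguished unramified representation come in pairs, up to roots of unity and powers of $q$.

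\subsubsection{}

For the whole space $\calS(X)$ of test functions on a $G$-variety, the condition is sharp. For surjective $v$, the orbits $\nu(\pi)$ of the irreducible subquotients of $\calS(X)$ are exactly those of the split semisimple parts of elements in the moment image (Theorem \ref{thm spectrum}).

We deduce a finiteness criterion (Theorem \ref{thm finite}). Let $G=G_1\times G_2$. On $\calS(X)$, the Bernstein center of $G$ is locally finite over that of $G_1$ if and only if the moment image contains no pair $(\xi_1,\xi_2)$ in which $\xi_1$ is nilpotent and $\xi_2$ has a non-zero split semisimple part. In one direction, both results hold also for the restriction to $G$ of an irreducible representation of a bigger group.

\subsubsection{}

A Bernstein morphism is an equivariant map from test functions on a degeneration of $X$ to test functions on $X$, which near infinity is the obvious identification. Such maps were constructed for the group in \cite{BeKa} and for spherical varieties, under a wavefront assumption, in \cite{SaVe}. Yom Din \cite{YD} constructed them for suitable degenerations of $F$-spherical spaces with finite multiplicities, from his Paley-Wiener theorem and Casselman's canonical pairing.

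We construct them for every smooth $G$-variety, along every divisor which is central in the sense of Knop (Theorem \ref{thm bernstein}). So every eigendistribution of the Bernstein center has an exact asymptotic expansion along such a divisor, even when multiplicities are infinite.

\subsubsection{}

Let us describe the closest earlier work. For spherical varieties of split groups, Sakellaridis \cite{Sa} located the unramified spectrum. Beuzart-Plessis \cite{BP} isolated the finiteness of the central torus of a spherical variety over the Bernstein center as the condition needed to remove the wavefront assumption from \cite{SaVe}, and showed that it would follow from a conjecture on supercuspidal representations. Our passage from finiteness to Bernstein morphisms follows his idea and that of \cite{YD}. What is new is the finiteness itself, and its validity beyond spherical varieties.

In the $F$-spherical case we also recover finite multiplicities (Corollary \ref{cor spherical}), proved for symmetric spaces in \cite{De} and for wavefront varieties in \cite{SaVe}. For real groups, microlocal conditions for distinction are due to Gourevitch and Sayag \cite{GoSa}, and for discrete decomposability to Kobayashi \cite{Ko}.

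\subsubsection{}

The proof uses one operation, Fourier expansion along a unipotent group normalized by $H$. It includes the root exchange of \cite{GiRaSo}. The expansions are steered by a cocharacter $S$, deformed to $S+\varepsilon Z$ as in the work of Gomez, Gourevitch and Sahi on Whittaker models (\cite{GGS1}, \cite{GGS2}). We carry an arbitrary subgroup along this deformation, and consider a counterexample for which $S$ is as long as possible, in the spirit of \cite{Ke}. Exponents of representations were measured by a valuation of the coefficient field by Dat \cite{Da}.

\subsubsection{}

There are limits to what we prove. A logarithm does not see roots of unity or powers of $q$, so it says nothing about Arthur's $SL_2$. For an individual $\pi$ our condition is necessary but not sufficient. We do not claim that the nilpotent part lies in a maximal orbit of the wave front set, as is conjectured in \cite{GoSa} for spherical subgroups. Characteristic zero is used throughout.

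\subsection{Contents}

\subsubsection{}

In \S\ref{sec logs} we define $d\theta$ and $\nu(\pi)$, and in \S\ref{sec main} we state the main theorems.

\subsubsection{}

In \S\ref{sec framework} we formulate the proposition on which they rest. In \S\ref{sec proof main} we deduce them from it.

\subsubsection{}

In \S\ref{sec bernstein} we construct Bernstein morphisms and treat the $F$-spherical case.

\subsubsection{}

The statements of \S\ref{sec framework} are proved in \S\ref{sec proofs}. A geometric proposition used in \S\ref{sec bernstein} is proved in \S\ref{sec central}.

\subsection{Notations and conventions}

\subsubsection{}

$F$ is a finite extension of $\bbQ_p$, with uniformizer $\varpi$, and $\psi$ is a non-trivial smooth character of $F$. Varieties, groups, algebraic characters and cocharacters are defined over $F$. Algebraic groups are linear, and $X^*(H)$ is the group of algebraic characters of $H$. When we speak of representations or of conjugacy, a group stands for its group of $F$-points.

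\subsubsection{}

$G$ is a connected reductive group, $G_\der$ its derived group, and $P_0=L_0U_0$ a minimal parabolic. For a reductive group $L$, we write $A_L$ for its maximal split central torus, and we put $A_0=A_{L_0}$.

We identify $\fg$ with $\fg^*$ by the trace form $\langle\,,\rangle$ of a faithful representation. A semisimple element is \textbf{split} if it lies in the Lie algebra of a split torus. For a parabolic $P=LU$ we regard $\fl^*$ as a subspace of $\fg^*$, and then $X^*(L)\otimes F=\Lie(A_L)$.

\subsubsection{}\label{sssec coefficients}

Representations are smooth and complex. Jacquet modules $M_U$ are not normalized. The statements of \S\ref{sec main} do not involve the topology of $\bbC$, so they hold over any field abstractly isomorphic to $\bbC$. We refer to \cite{Be} and \cite{Re} for the standard theory.

\section{Logarithms of characters and of representations}\label{sec logs}

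In this section we attach elements of the dual Lie algebra to smooth characters and to irreducible representations.

\subsection{Logarithms}

\subsubsection{}

A \textbf{logarithm} is a homomorphism $v$ from $\bbC^\times$ to the additive group $F$, with $v(q)=0$. It kills the group $\Gamma$ of numbers some positive power of which lies in $q^\bbZ$. We call $v$ \textbf{faithful} if it induces an isomorphism $\bbC^\times/\Gamma\to F$. Faithful logarithms exist, as both sides are $\bbQ$-vector spaces whose dimension is the continuum. From now on we fix a logarithm $v$, not necessarily faithful.

\subsection{The derivative of a smooth character}

\subsubsection{}

A \textbf{coefficient ring} is a commutative local $\bbC$-algebra $\calO$ with residue field $\bbC$. Its roots of unity lie in $\bbC$. Let $H$ be a connected algebraic group and $\theta:H\to\calO^\times$ a smooth character, with reduction $\bar\theta:H\to\bbC^\times$. Choose a Levi decomposition $H=R\ltimes N$.

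\subsubsection{}

On $N$, the character $\theta$ takes values in roots of unity. So it equals $\psi\circ\phi$ for a unique algebraic homomorphism $\phi:N\to\mathbb G_a$. This $\phi$ is $H$-invariant, and we extend it to $H$ trivially on $R$. Unipotent elements of $R$ are commutators, by the Jacobson-Morozov theorem. Hence $\phi:H\to\mathbb G_a$ is the unique algebraic homomorphism such that
\begin{equation}\label{eq phi}
\theta(u)=\psi(\phi(u))\quad\text{for all unipotent }u\in H.
\end{equation}

\subsubsection{}

The homomorphism $v\circ\bar\theta$ kills all compact subgroups. These generate, together with $A_R$, a subgroup of finite index in $H$. Hence there is a unique $\nu=\sum\lambda_i\otimes c_i\in X^*(H)\otimes F$ such that
\begin{equation}\label{eq nu}
v(\bar\theta(h))=\sum c_i\val(\lambda_i(h))\quad\text{for all }h\in H.
\end{equation}

\subsubsection{}

The \textbf{derivative} of $\theta$ is
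$$d\theta:=d\phi+\sum c_i\,d\lambda_i\in\fh^*.$$
It vanishes on $[\fh,\fh]$ and is additive in $\theta$. By \eqref{eq phi} and \eqref{eq nu}, it commutes with pullback along algebraic homomorphisms. Characters with values in $q^{\bbQ}$, such as powers of modulus characters, have derivative zero.

\subsection{The logarithm of an irreducible representation}

\subsubsection{}

Let $\sigma$ be an irreducible cuspidal representation of a Levi subgroup $L$. The derivative of its central character on $A_L$ is an element of $X^*(A_L)\otimes F=X^*(L)\otimes F\subset\fg^*$. If $\pi$ is irreducible with cuspidal support $(L,\sigma)$, we denote the $G$-orbit of this element by $\nu(\pi)$, or by $\nu(L,\sigma)$, and call it the \textbf{logarithm} of $\pi$.

\subsubsection{}\label{sssec twist}

We can write $\sigma=\sigma_0\otimes\chi$, where $\chi$ is unramified and the central character of $\sigma_0$ has finite order on $A_L$. Then $\nu(\sigma_0)=0$, and $\nu(L,\sigma)$ is the orbit of $d\chi$.

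If $\tau$ is irreducible and $\nu(\tau)=0$, then the same holds for all irreducible subquotients of its Jacquet modules. Also, the central character of $\tau$ has derivative zero on $A_G$.

\subsubsection{}\label{sssec jordan}

Let $P=LU$ be a parabolic, let $\nu\in X^*(L)\otimes F$, and let $e\in\fl^*$ be nilpotent. If $\xi\in\fg^*$ agrees with $\nu+e$ on $\fp$, then $\xi_s$ is conjugate to $\nu$. Indeed, $\xi$ lies in $\nu+e+\fu\subset\fp$, and a semisimple element of $\fp$ is $U$-conjugate to its projection to $\fl$.

\subsection{The wave front set}

\subsubsection{}

Let $\tau$ be an irreducible representation of $G$. Let $P=LU$ be a parabolic, possibly $G$ itself, and let $e\in\fl^*$ be nilpotent. Grade $\fl$ by the semisimple element of an $\mathfrak{sl}_2$-triple in which $e$ has weight $-2$. Then $\psi\circ e$ defines a character of the group $L_{\geq2}=\exp(\fl_{\geq2})$. We let $\WF(\tau)\subset\fg^*$ be the union of the $G$-orbits of those $e$, for all $P$, for which
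$$(\tau_U)_{L_{\geq2},\,\psi\circ e}\neq0.$$
Its closure is the usual wave front set (\cite{MoWa}, \cite{Va}), but we will not use this.

\subsubsection{}\label{sssec WF}

Twisted Jacquet functors are exact. So $\WF(\tau')\subset\WF(\tau)$ whenever $\tau'$ is an irreducible subquotient of a Jacquet module of $\tau$. For a product of two groups, $\WF(\tau_1\boxtimes\tau_2)=\WF(\tau_1)\times\WF(\tau_2)$.

\section{The spectrum of a $p$-adic $G$-variety}\label{sec main}

In this section we state the main results, Theorems \ref{thm orbit}, \ref{thm spectrum} and \ref{thm finite}.

\subsection{The orbit theorem}

\subsubsection{}

By \S\ref{sssec twist}, every irreducible $\pi$ is a quotient of some $\Ind_P^G(\tau\otimes\chi)$, where $P=LU$ is a parabolic, $\tau$ is an irreducible representation of $L$ with $\nu(\tau)=0$, and $\chi$ is a character of $L$. If $\nu(\pi)=0$, one may take $P=G$ and $\tau=\pi$.

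\begin{theorem}\label{thm orbit}
Let $\pi$ be an irreducible representation of $G$, presented as above. Let $H\subset G$ be a connected algebraic subgroup and $\theta:H\to\bbC^\times$ a smooth character. If $\Hom_H(\pi,\theta)\neq0$, then there is $\xi\in\fg^*$ such that
$$\xi|_\fh=d\theta\quad\text{and}\quad\xi_s\in\nu(\pi).$$
Moreover, $\xi$ can be chosen conjugate to an element of $d\chi+\WF(\tau)+\fp^\perp$.
\end{theorem}

\subsection{Spectra}

\subsubsection{}\label{sssec supp}

The Bernstein center $\fz(G)$ is the ring of regular functions on the variety $\Theta(G)$ of cuspidal supports. Let $M$ be a representation of $G$. The annihilator in $\fz(G)$ of a vector $m\in M$ defines a closed subscheme $Y(m)\subset\Theta(G)$, which meets only finitely many components. The \textbf{spectrum} $\supp M$ is the union of the sets of points of the $Y(m)$.

It is also the set of cuspidal supports of the irreducible subquotients of $M$. Indeed, let $M'$ be generated by $m$, and let $K$ be a compact open subgroup fixing $m$. Then $(M')^K$ is finitely generated over $\fz(G)$. So by Nakayama's lemma $M'$ has an irreducible quotient at each point of $Y(m)$. The other inclusion is clear.

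\subsubsection{}

Let $X$ be a $G$-variety, possibly singular or reducible, and $\calL$ a $G$-equivariant line bundle on it. We denote by $\calS(X)$ the space of locally constant, compactly supported sections of $|\calL|$ on $X(F)$. The main cases are functions and densities. The \textbf{moment image} is
$$\mu_X:=\bigcup_{x\in X(F)}\fg_x^\perp\subset\fg^*.$$
For smooth $X$, it is the image of $(T^*X)(F)$ under the moment map.

For $\Xi\subset\fg^*$, let $\spl(\Xi)$ be the set of orbits of those $\xi_s$, $\xi\in\Xi$, which are split.

\begin{theorem}\label{thm spectrum}\
\begin{enumerate}
\item For every $G$-variety $X$ we have $\nu(\supp\calS(X))\subset\spl(\mu_X)$. If $v$ is surjective, this is an equality.
\item Let $G\subset G'$ be connected reductive groups, and $\Pi$ an irreducible representation of $G'$ with $\nu(\Pi)=0$. Then $\nu(\supp\Pi|_G)\subset\spl(\WF(\Pi)|_\fg)$.
\end{enumerate}
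\end{theorem}

\subsubsection{}

For $x\in X(F)$, let $\Lambda_x\subset X^*(P_0)$ be the lattice of characters trivial on the stabilizer of $x$ in $P_0$. We will see that $\spl(\mu_X)$ consists of the orbits which meet some $\Lambda_x\otimes F$. So, modulo $\Gamma$, the continuous parameters of $X$ in all Bernstein components are those already seen in the unramified principal series.

\begin{corollary}\label{cor dim}
If $X(F)\neq\emptyset$, then $\max_{f\in\calS(X)}\dim Y(f)=\max_{x\in X(F)}\rk\Lambda_x$.
\end{corollary}

\subsection{The finiteness criterion}

\subsubsection{}

Let $G=G_1\times G_2$. A representation $M$ of $G$ is \textbf{finite over $G_1$} if, for every $m\in M$, the module $\fz(G)m$ is finitely generated over $\fz(G_1)$. A subset $\Xi\subset\fg_1^*\times\fg_2^*$ is \textbf{finite over $G_1$} if it contains no pair $(\xi_1,\xi_2)$ with $\xi_1$ nilpotent and $(\xi_2)_s$ split and non-zero. Neither notion involves $v$.

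\begin{theorem}\label{thm finite}
Let $G=G_1\times G_2$.
\begin{enumerate}
\item For every $G$-variety $X$, the representation $\calS(X)$ is finite over $G_1$ if and only if $\mu_X$ is.
\item Let $\Pi$ be any irreducible representation of a connected reductive group $G'\supset G$. If $\WF(\Pi)|_\fg$ is finite over $G_1$, then so is $\Pi|_G$.
\end{enumerate}
\end{theorem}

\subsubsection{}

For trivial $G_1$, the conclusion of (2) says that $\Pi|_G$ is a union of representations of finite length. This is a $p$-adic counterpart of the criterion of \cite{Ko}. The case $G_2=\Gm$ of (1) will give the Bernstein morphisms.

\section{An unfolding framework}\label{sec framework}

In this section we formulate the proposition behind the three theorems, and the two tools used to prove it. Throughout, $\calO$ is a coefficient ring. For a representation $V$ of $H$ and a smooth character $\theta:H\to\calO^\times$, we put
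$$V_{H,\theta}:=(V\otimes\calO)/\langle hw-\theta(h)w\rangle.$$
We allow rings other than $\bbC$ in order to detect subquotients, and not only quotients.

\subsection{Localization to an orbit}

\subsubsection{}

The following is due to Bernstein and Zelevinsky. It combines the localization principle and the constructibility of algebraic actions (\cite[Theorems 6.9 and 6.15]{BeZe}) with Frobenius reciprocity (\cite[2.29]{BeZe}).

\begin{lemma}\label{lem local}
Let an algebraic group $H$ act on a variety $E$, and let $\calF$ be an $H$-equivariant $\ell$-sheaf on $E(F)$. If $\Gamma_c(E(F),\calF)_H\neq0$, then $(\calF_x)_{H_x,\delta}\neq0$ for some $x\in E(F)$. Here $\delta:H_x\to q^\bbZ$ is a ratio of modulus characters.
\end{lemma}

The conclusion remains true if $H_x$ is replaced by its identity component $H_x^\circ$. Notice that $d\delta=0$.

\subsection{Fourier expansion}

\subsubsection{}

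The next lemma compares one step of unfolding with its effect on $\fg^*$.

\begin{lemma}\label{lem step}
Let $V$ be a representation of $G$, let $H\subset G$ be a connected algebraic subgroup, and suppose that $V_{H,\theta}\neq0$. Let $U\subset G$ be a unipotent subgroup normalized by $H$, such that $[\fu,\fu]\subset\fh$ and $d\theta([\fu,\fu])=0$. Then there are a connected algebraic subgroup $H'$ with $U\subset H'\subset HU$ and a smooth character $\theta':H'\to\calO^\times$ such that:
\begin{enumerate}
\item $V_{H',\theta'}\neq0$.
\item $d\theta'=d\theta$ on $\fh\cap\fu$.
\item Every $\xi\in\fg^*$ which extends $d\theta'$ has a $U$-conjugate which extends $d\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
See \S\ref{ssec proof step}.
\end{proof}

\subsection{The main proposition}

\begin{proposition}\label{prop main}
Let $\tau$ be an irreducible representation of $G$ with $\nu(\tau)=0$. Let $H$ be a connected algebraic group, $H\to G$ a homomorphism with unipotent kernel, and $\theta:H\to\calO^\times$ a smooth character. If $\tau_{H,\theta}\neq0$, then $d\theta$ is the pullback of an element of $\WF(\tau)$.
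\end{proposition}

\begin{proof}
See \S\ref{ssec proof prop}.
\end{proof}

\section{Proof of the main theorems}\label{sec proof main}

In this section we deduce the results of \S\ref{sec main} from Proposition \ref{prop main}.

\subsection{Proof of Theorem \ref{thm orbit}}

\subsubsection{}

The representation $\Ind_P^G(\tau\otimes\chi)$ is the space of sections of a sheaf on $G/P$, and its $(H,\theta)$-coinvariants are non-zero. Apply Lemma \ref{lem local}. After conjugating $(H,\theta)$, we get
$$\tau_{(H\cap P)^\circ,\ \theta\delta\chi^{-1}}\neq0.$$
Proposition \ref{prop main}, for $(H\cap P)^\circ\to L$, gives $e\in\WF(\tau)$ with $d\chi+e=d\theta$ on $\fh\cap\fp$. So some $\xi\in\fg^*$ equals $d\chi+e$ on $\fp$ and $d\theta$ on $\fh$. By \S\ref{sssec jordan}, $\xi_s$ is conjugate to $d\chi$, whose orbit is $\nu(\pi)$. \qed

\subsection{Proof of Theorem \ref{thm spectrum}}

\subsubsection{}\label{sssec detect}

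Let $M$ be a representation of $G$ with an irreducible subquotient $\pi$. For some parabolic $P=LU$, the module $M_U$ has an irreducible cuspidal subquotient $\sigma=\sigma_0\otimes\chi$, with $\nu(\sigma_0)=0$ and $d\chi\in\nu(\pi)$.

Let $L^1\subset L$ be the subgroup generated by the compact subgroups. Let $\calO$ be the localization of $\bbC[L/L^1]$ at the augmentation ideal, and $\kappa:L\to\calO^\times$ the tautological character. The functor
$$W\longmapsto(W\otimes\sigma^\vee)_{L^1}\otimes_{\bbC[L/L^1]}\calO$$
on representations of $L$ is exact, because $\sigma|_{L^1}$ is injective. It does not vanish on $\sigma$, so it does not vanish on $M_U$. In other words,
\begin{equation}\label{eq detect}
(M\otimes\sigma_0^\vee)_{P,\,\chi\kappa}\neq0.
\end{equation}
Notice that $d\kappa=0$.

\subsubsection{}

Take $M=\calS(X)$, and apply Lemma \ref{lem local} to \eqref{eq detect} and the action of $P$ on $X$. For some $x\in X(F)$ we get $(\sigma_0^\vee)_{P_x^\circ,\,\chi\kappa\delta}\neq0$. Here $\delta$ has values in $q^\bbZ$, and includes the action on the fiber of $|\calL|$.

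Proposition \ref{prop main} gives a nilpotent $e\in\fl^*$ such that $d\chi-e$ vanishes on $\fp\cap\fg_x$. So $d\chi-e$ extends from $\fp$ to an element $\xi\in\fg_x^\perp$, and $\xi_s\in\nu(\pi)$ by \S\ref{sssec jordan}. This is the inclusion in (1).

\subsubsection{}

Take $M=\Pi|_G$, and apply Proposition \ref{prop main} to \eqref{eq detect}, for the embedding $P\to G'\times L$ and the representation $\Pi\boxtimes\sigma_0^\vee$. We get $e'\in\WF(\Pi)$ and a nilpotent $e\in\fl^*$ with $e'=d\chi-e$ on $\fp$. By \S\ref{sssec jordan}, this proves (2).

\subsubsection{}\label{sssec Lambda}

We turn to the equality in (1). Suppose that $\xi\in\fg_x^\perp$ and that $\xi_s$ is split. The centralizer of $\xi_s$ is a Levi subgroup, and the nilpotent part of $\xi$ lies in the nilradical of one of its minimal parabolics. So, after conjugating $x$ and $\xi$, we have $\xi_s\in\Lie(A_0)$ and $\xi-\xi_s\in\fu_0$.

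Then $\xi|_{\fp_0}$ is the element $\xi_s$ of $X^*(P_0)\otimes F$. It vanishes on $\fp_0\cap\fg_x$, which means that $\xi_s\in\Lambda_x\otimes F$. Conversely, every element of $\Lambda_x\otimes F$ extends from $\fp_0$ to an element of $\fg_x^\perp$.

\subsubsection{}\label{sssec family}

Let $J$ be the stabilizer of $x$ in $P_0$. The compactly supported sections over the $P_0$-orbit of $x$ form a $P_0$-subquotient of $\calS(X)$. By Frobenius reciprocity, a character of $P_0$ is a quotient of it as soon as its restriction to $J$ is $|\beta|$, for a certain $\beta\in X^*(J)$.

The space $X^*(J)\otimes\bbQ$ injects into the corresponding space for a maximal split torus of $J$, and this torus maps injectively to $A_0$. So $n\beta$ extends to some $\beta'\in X^*(P_0)$, for some $n>0$. Therefore all the characters
\begin{equation}\label{eq family}
|\beta'|^{1/n}\prod_i z_i^{\val\lambda_i}\qquad(\lambda_i\in\Lambda_x,\ z_i\in\bbC^\times)
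\end{equation}
are subquotients of $\calS(X)_{U_0}$.

The ring $\fz(G)$ acts on this Jacquet module through the Harish-Chandra homomorphism $\fz(G)\to\fz(L_0)$. Hence the characters \eqref{eq family}, shifted by the usual square root of the modulus character, define points of $\supp\calS(X)$. Their derivatives are the elements $\sum\lambda_i\otimes v(z_i)$, which fill $\Lambda_x\otimes F$ if $v$ is surjective. \qed

\subsection{Proof of Corollary \ref{cor dim}}

\subsubsection{}\label{sssec countable}

The space $\calS(X)$ has countable dimension, so its spectrum is the union of countably many $Y(f)$. An irreducible variety contained in the spectrum thus lies in a single $Y(f)$. Applying this to the family \eqref{eq family} gives the inequality $\geq$.

\subsubsection{}

Take $v$ faithful. For a split semisimple element, consider the dimension of the $\bbQ$-span of its eigenvalues in a faithful representation. This is a conjugacy invariant, and on $\Lambda_x\otimes F$ it is at most $\rk\Lambda_x$.

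If $\dim Y(f)=d$, then $Y(f)$ has a point $(L,\sigma_0\otimes\chi)$ such that $\nu(\sigma_0)=0$ and $d$ of the coordinates of the unramified character $\chi$ are algebraically independent over $\bbQ$. The invariant of $d\chi$ is then at least $d$. Theorem \ref{thm spectrum} and \S\ref{sssec Lambda} give the inequality $\leq$. \qed

\subsection{Proof of Theorem \ref{thm finite}}

\subsubsection{}

Let $M$ be $\calS(X)$ or $\Pi|_G$, and suppose that it is not finite over $G_1$. For some $m\in M$, the affine morphism $Y(m)\to\Theta(G_1)$ is then not finite, and hence not proper. So $Y(m)$ has a $\bbC((t))$-point whose image in $\Theta(G_1)$ extends to $\bbC[[t]]$, while its image in $\Theta(G_2)$ does not.

\subsubsection{}

Let $k$ be the field of Puiseux series in $t$. It is abstractly isomorphic to $\bbC$, so by \S\ref{sssec coefficients} we may take it as the field of coefficients. We use the logarithm
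$$v=\ord_t:k^\times\to\bbQ\subset F.$$
It kills $\bbC^\times$, so every irreducible representation defined over $\bbC$ has logarithm zero. Extension of scalars from $\bbC$ to $k$ preserves wave front sets and commutes with Bernstein's description of the center.

Our point is therefore a point $(L,\sigma\otimes\chi)$ of $\supp(M\otimes k)$, where $\sigma$ is defined over $\bbC$ and $\chi=(\chi_1,\chi_2)$ is a $k$-valued unramified character. The torus of unramified characters is finite over the corresponding component of $\Theta(G_i)$. So the image of our point in $\Theta(G_i)$ extends to $\bbC[[t]]$ if and only if the values of $\chi_i$ have order zero. Thus $d\chi_1=0$ and $d\chi_2\neq0$. By Theorem \ref{thm spectrum}, the set $\mu_X$, respectively $\WF(\Pi)|_\fg$, is not finite over $G_1$.

\subsubsection{}

Conversely, suppose that $\mu_X$ is not finite over $G_1$. By \S\ref{sssec Lambda}, some $\Lambda_x\otimes F$ contains a non-zero element whose first component is zero. Then $\Lambda_x$ itself contains such an element $\lambda$. The characters $|\beta'|^{1/n}z^{\val\lambda}$ give a curve in $\supp\calS(X)$ which maps to one point of $\Theta(G_1)$. By \S\ref{sssec countable} it lies in some $Y(f)$, and this $Y(f)$ is not finite over $\Theta(G_1)$. \qed

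\section{Bernstein morphisms along central divisors}\label{sec bernstein}

In this section we apply Theorem \ref{thm finite} to the scaling action on a normal bundle. Until \S\ref{ssec spherical}, we fix a smooth irreducible $G$-variety $\Xb$ and a smooth irreducible $G$-stable divisor $D\subset\Xb$ with $D(F)\neq\emptyset$. We put $X=\Xb\setminus D$ and $\fz=\fz(G)$. The line bundle $\calL$ is given on $\Xb$ and pulled back to all other spaces.

\subsection{Degeneration of $X$}

\subsubsection{}

Let $\calX$ be the total space of the line bundle attached to $D$, with the zero section removed. It is a $G\times\Gm$-variety. Let $s$ be the canonical section, and define $t:\calX\to\bbA^1$ by $s=t(\ell)\,\ell$.

The fiber of $t$ over $c\neq0$ is identified with $X$ by $x\mapsto c^{-1}s(x)$. The fiber over $0$ is the normal bundle of $D$ without its zero section. We denote it by $\calN$ and call it the \textbf{degeneration} of $X$ along $D$.

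\subsubsection{}\label{sssec fibers}

For $\Phi\in\calS(\calX)$, let $\Phi_c$ be the restriction of $\Phi$ to the fiber over $c$. Every element of $\calS(\calN)$ has the form $\Phi_0$. For $a,c\in F^\times$ we have $(a\cdot\Phi)_c=\Phi_{ac}$. If $\Phi_0=0$, then $\Phi_c=0$ for all small $c$, as $\Phi$ has compact support.

\subsubsection{}

A \textbf{Bernstein morphism} along $D$ is a $G$-equivariant map $B:\calS(\calN)\to\calS(X)$ such that, for every $\Phi\in\calS(\calX)$,
$$B(c\cdot\Phi_0)=\Phi_c\quad\text{for all small enough }c\in F^\times.$$

\subsubsection{}

The divisor $D$ is \textbf{central} if $\ord_D(u)=0$ for every non-zero $P_0$-invariant rational function $u$ on $X$. See \cite{KnKr} for central valuations, which form a Weyl chamber whose dimension is the $F$-rank of $X$. If $P_0$ has a dense orbit on $X$, then every $D$ is central.

\subsection{The Bernstein morphism}

\begin{theorem}\label{thm bernstein}
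The representation $\calS(\calN)$ of $G\times\Gm$ is finite over $G$ if and only if $D$ is central. In that case there is a unique Bernstein morphism $B:\calS(\calN)\to\calS(X)$.
\end{theorem}

\subsubsection{}

Let $\mu$ and $\zeta$ be the moment maps of $G$ and of $\Gm$ on $T^*\calN$. If $D$ is central, then by Proposition \ref{prop central} the function $\zeta$ vanishes wherever $\mu$ is nilpotent. So $\calS(\calN)$ is finite over $G$, by Theorem \ref{thm finite}.

If $D$ is not central, take a $P_0$-invariant $u$ with $\ord_D(u)\neq0$. Its leading term $\bar u$ is a $P_0$-invariant rational function on $\calN$, homogeneous of non-zero degree. At a general $F$-point, the covector $d\bar u$ has $\zeta\neq0$, and its $\mu$ lies in $\fp_0^\perp$, so is nilpotent. By the same theorem, $\calS(\calN)$ is not finite over $G$.

\subsubsection{}\label{sssec polynomial}

Assume that $D$ is central. Let $\gamma$ denote the action of $\varpi\in\Gm$, and let $f=\Phi_0\in\calS(\calN)$. Both $\gamma$ and $\gamma^{-1}$ preserve a finitely generated $\fz$-module containing $f$. So there are $p_1,p_2\in\fz[x]$ with $p_i(\gamma)f=0$, where $p_1$ is monic and $p_2(0)=1$. For $n>\deg p_2$, the polynomial $p=x^np_1+p_2$ has leading and constant coefficients equal to $1$, and $p(\gamma)f=0$.

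\subsubsection{}

By \S\ref{sssec fibers}, $(p(\gamma)\Phi)_c=0$ for small $c$. So the sequence $n\mapsto\Phi_{\varpi^n}$ in $\calS(X)$ satisfies the linear recurrence defined by $p$, for large $n$. This recurrence can be solved in both directions. Hence it has a unique solution $(b_n)_{n\in\bbZ}$ with $b_n=\Phi_{\varpi^n}$ for large $n$. We set
$$B(f):=b_0.$$
This is Casselman's construction as used in \cite{YD}, with $\fz$ in place of $\bbC$.

\subsubsection{}

The sequence $(b_n)$ does not depend on $\Phi$, by \S\ref{sssec fibers}. It does not depend on $p$, since two choices can be compared with their product. It follows that $B$ is linear and $G$-equivariant, and that $B(\gamma^nf)=b_n$. Thus $B(c\cdot\Phi_0)=\Phi_c$ for $c=\varpi^n$ and large $n$. As $\Phi$ has only finitely many translates by units of $F$, the equality holds for all small $c$.

Any Bernstein morphism $B'$ commutes with $\fz$. So $n\mapsto B'(\gamma^nf)$ solves the same recurrence and agrees with $(b_n)$ for large $n$. Therefore $B'=B$, and Theorem \ref{thm bernstein} is proved. \qed

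\subsection{Asymptotic expansions}

\begin{corollary}
Let $D$ be central. Let $\varphi$ be a linear functional on $\calS(X)$ which vanishes on $I\calS(X)$, for an ideal $I\subset\fz$ of finite codimension. Then for every $\Phi\in\calS(\calX)$, the function $c\mapsto\varphi(\Phi_c)$ agrees near $0$ with a finite linear combination of functions $\chi(c)\val(c)^j$, where the $\chi$ are smooth characters of $F^\times$.
\end{corollary}

\begin{proof}
For small $c$, the value is $\varphi(B(c\cdot\Phi_0))$. Let $W=\fz(G\times\Gm)\Phi_0$. The restriction of $\varphi\circ B$ to $W$ factors through $W/IW$, which is a finite-dimensional representation of $F^\times$.
\end{proof}

\subsection{The $F$-spherical case}\label{ssec spherical}

\begin{corollary}\label{cor spherical}
Let $H\subset G$ be an algebraic subgroup such that $P_0$ has a dense orbit on $X=G/H$. Let $\calS(X)$ be the space of test functions or of test densities. Then $\calS(X)^K$ is finitely generated over $\fz$, for every compact open subgroup $K\subset G$.
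\end{corollary}

\subsubsection{}

By equivariant resolution of singularities, choose a smooth projective $G$-variety $\Xb\supset X$ with two properties. Its boundary is a divisor with strict normal crossings and components $D_1,\dots,D_r$. The map $x\mapsto\fg_x$ extends to a morphism from $\Xb$ to the Grassmannian of $\fg$.

The bundle $\fg/\fg_x$ then maps to the logarithmic tangent bundle of $\Xb$, and the determinant of this map vanishes on a union of some of the $D_i$. If $D_i(F)\neq\emptyset$, then $G$ has a dense orbit on the normal bundle of $D_i$, by Proposition \ref{prop central}. So the determinant does not vanish along this $D_i$. Hence $\fg$ spans the logarithmic tangent space at every $F$-point.

\subsubsection{}

Let $\calX\to\Xb$ now be the product of the $r$ punctured line bundles attached to the $D_i$, with its map $t:\calX\to\bbA^r$. This map is smooth, and its relative tangent bundle is the pullback of the logarithmic tangent bundle. So $G\times\calX\to\calX\times_{\bbA^r}\calX$ is open on $F$-points. Each point of $\calX(F)$ thus has a compact open neighborhood $Y$ which meets each fiber of $t$ within one $K$-orbit.

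Finitely many such $Y_j$ have images covering $\Xb(F)$. Choose $K$-invariant $\Phi^j\in\calS(\calX)$ with support $KY_j$. The restrictions $\Phi^j_c$, for $c\in(F^\times)^r$, span $\calS(X)^K$. After adding to the $\Phi^j$ their finitely many translates by units, it is enough to take $c=(\varpi^{n_1},\dots,\varpi^{n_r})$. The $n_i$ may be taken bounded below, since the supports are compact.

\subsubsection{}

Consider $\calX_i=\{t_i=0\}$, with the action of $G$ and of the $i$-th factor $\Gm$, and suppose that it has $F$-points. A dense open part of it is the product of an open part of the normal bundle of $D_i$ with $\Gm^{r-1}$, and the action is on the first factor. So equation \eqref{eq integral} holds on $T^*\calX_i$, and $\calS(\calX_i)$ is finite over $G$. If there are no $F$-points, then $\calS(\calX_i)=0$.

As in \S\ref{sssec polynomial}, we find a monic $p_i\in\fz[x]$ such that all the $p_i(\gamma_i)\Phi^j$ vanish on $\calX_i$, and hence wherever $|t_i|$ is small. So $\Phi^j_c$ satisfies a monic recurrence in $n_i$, beyond a bound which does not depend on the other exponents. Finitely many of the $\Phi^j_c$ therefore generate $\calS(X)^K$ over $\fz$. \qed

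\subsubsection{}

Let $V$ have finite length. It is a quotient of a finite sum of copies of $C_c^\infty(G/K)$ for some $K$. So $V_H$ is a quotient of a finite sum of copies of the space of $K$-invariant test densities on $G(F)/H(F)$. It is killed by an ideal of finite codimension in $\fz$, so it is finite-dimensional by the corollary.

The proof of the Paley-Wiener theorem \cite[Theorem 3.1]{YD} uses its finite multiplicity hypothesis only for this finite-dimensionality and for finite generation. So the hypothesis can be dropped for algebraic subgroups over $p$-adic fields.

\section{Proofs}\label{sec proofs}

In this section we prove Lemma \ref{lem step} and Proposition \ref{prop main}.

\subsection{Proof of Lemma \ref{lem step}}\label{ssec proof step}

\subsubsection{}

The group $[U,U]$ lies in $H$, and $\theta$ is trivial on it. Let $W=V_{[U,U]}\otimes\calO$, with the action of $H$ twisted by $\theta^{-1}$. Then $W_H=V_{H,\theta}\neq0$.

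The vector group $U/[U,U]$ acts smoothly on $W$. By Fourier transform, $W$ is the space of compactly supported sections of an $H$-equivariant $\ell$-sheaf on $(\fu/[\fu,\fu])^*$. Its stalk at $\phi$ is $V_{U,\psi\circ\phi}$, taken with coefficients in $\calO$. By Lemma \ref{lem local}, there are $\phi$ and a non-zero quotient $Q$ of $V\otimes\calO$ on which $U$ acts by $\psi\circ\phi$ and $H_\phi^\circ$ acts by $\theta\delta$.

\subsubsection{}

Put $H'=H_\phi^\circ U$. The group $H\cap U$ is unipotent, hence connected, and it fixes $\phi$. So it equals $H_\phi^\circ\cap U$. As it has trivial Galois cohomology, $H'(F)=H_\phi^\circ(F)U(F)$.

On $H\cap U$ the two characters take values in $\bbC$, and they agree because $Q\neq0$. So they define a character $\theta'$ of $H'$ which satisfies (1). We have $d\theta'=d\theta$ on $\fh_\phi$ and $d\theta'=\phi$ on $\fu$. In particular, (2) holds.

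\subsubsection{}

Let $\xi$ extend $d\theta'$. For $u\in\fu$ and $y\in\fh$ we have
$$\xi(\Ad(\exp u)y)=\xi(y)+\phi([u,y]),$$
since the higher terms lie in $[\fu,\fu]$. The common kernel of the functionals $\phi([u,\cdot])$ on $\fh$ is $\fh_\phi$, so these functionals fill $(\fh/\fh_\phi)^*$. This space contains $d\theta-\xi|_\fh$, which proves (3). \qed

\subsection{Proof of Proposition \ref{prop main}}\label{ssec proof prop}

\subsubsection{}

We use induction on the split rank of $G_\der$. Since $\tau_{H,\theta}\neq0$, the character $\theta$ is trivial on the unipotent kernel of $H\to G$. So we may replace $H$ by its image.

Call a pair $(H,\theta)$, with $H\subset G$ connected, \textbf{bad} if $\tau_{H,\theta}\neq0$ and no element of $\WF(\tau)$ extends $d\theta$. Conjugates of bad pairs are bad, and Lemma \ref{lem step} turns a bad pair into a bad pair. We assume that a bad pair exists and derive a contradiction.

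\subsubsection{}

A \textbf{rational cocharacter} is an element $S=\frac1n d\lambda(1)\in\fg$, where $\lambda$ is a cocharacter of $G_\der$. A rational linear combination of two commuting rational cocharacters is again one. The number $|S|^2=\langle S,S\rangle$ is rational, and is positive if $S\neq0$.

Write $\fg_i$ for the eigenspaces of $S$ on $\fg$, and $\fg_{>i}$, $\fg_{\geq i}$ for their sums. We add $S$ to the notation when necessary. Say that $(H,\theta)$ is \textbf{adapted} to $S$ if
$$\fg_{>1}\subset\fh\subset\fg_{\geq0}\quad\text{and}\quad d\theta(\fg_{>2})=0.$$
Every pair is adapted to $S=0$.

Fix a maximal split torus of $G_\der$ and a set of simple roots. Let $\Sigma$ be the set of dominant rational cocharacters of this torus to which some bad pair is adapted. It contains $0$.

\subsubsection{}

We claim that $\alpha(S)\leq2$ for every $S\in\Sigma$ and every simple root $\alpha$. Otherwise, let $P=LU$ be the standard maximal parabolic attached to $\alpha$. Then $\fu\subset\fg_{>2}$ and $\fg_{\geq0}\subset\fp$. So a bad pair adapted to $S$ has $U\subset H\subset P$, with $\theta$ trivial on $U$.

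It follows that $(\tau_U)_{H,\theta}\neq0$. As $\tau_U$ has finite length, $\tau'_{H,\theta}\neq0$ for some irreducible subquotient $\tau'$ of $\tau_U$. By \S\ref{sssec twist} and the induction hypothesis for $H\to L$, the functional $d\theta$ is the pullback of an element of $\WF(\tau')$. By \S\ref{sssec WF}, the pair is not bad.

\subsubsection{}

The hyperplanes $\alpha=0$, $\alpha=1$ and $\alpha=2$, for all roots $\alpha$, cut the dominant chamber into finitely many cells. A pair adapted to $S$ is adapted to every rational point in the closure of the cell of $S$. So $\Sigma$ is the set of rational points of a finite union of compact rational polytopes, and $|S|$ attains its maximum on $\Sigma$ at a vertex.

Fix such an $S$, and a bad pair $(H,\theta)$ adapted to it. Every rational cocharacter is conjugate to a dominant one. So no bad pair is adapted to a rational cocharacter longer than $S$.

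Put $\eta=d\theta$. Let $e\in\fg^*$ be equal to $\eta$ on $\fg_2$, and to zero on the other $\fg_i$. Let $G_0$ be the centralizer of $S$, and $\bar H\subset G_0$ the projection of $H$ from the parabolic with Lie algebra $\fg_{\geq0}$.

\begin{claim}\label{clm move}
Let $Z$ be a rational cocharacter which commutes with $S$, fixes $e$, and has $\langle S,Z\rangle\geq0$. If $\bar\fh\subset\fg_{\geq0}(Z)$, then $Z=0$.
\end{claim}

\begin{proof}
Let $S'=S+\varepsilon Z$, with $\varepsilon>0$ small and rational. Then
$$\fg_{\geq0}(S')=\fg_{>0}\oplus(\fg_0\cap\fg_{\geq0}(Z)),\qquad
\fg_{>2}(S')=\fg_{>2}\oplus(\fg_2\cap\fg_{>0}(Z)).$$
The first space contains $\fh$. The second lies in $\fh$, and $\eta$ vanishes on it because $Z$ fixes $e$.

Put $\fu=\fg_{>1}(S')$. It is normalized by $H$, and $[\fu,\fu]\subset\fg_{>2}(S')$. So Lemma \ref{lem step} gives a bad pair $(H',\theta')$ with $\fu\subset\fh'\subset\fh+\fu$. By part (2) of the lemma, $d\theta'$ vanishes on $\fg_{>2}(S')$. Thus $(H',\theta')$ is adapted to $S'$. But $|S'|>|S|$ unless $Z=0$.
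\end{proof}

\subsubsection{}

Regard $e$ as an element of $\fg_{-2}$. By the graded Jacobson-Morozov theorem, there is an $\mathfrak{sl}_2$-triple $(e^+,h,e)$ with $e^+\in\fg_2$ and $h\in\fg_0$. If $e=0$, we take $e^+=h=0$. We show that $S=h$.

For $y\in\fh$ with component $y_0\in\fg_0$, and for $w\in\fg_2\subset\fh$, we have
$$0=\eta([y,w])=e([y_0,w]).$$
So $\bar\fh$ centralizes $e$. The weights of $h$ on the centralizer of $e$ are $\leq0$. On $\fg_0$ the element $Z=S-h$ acts as $-h$, so $\bar\fh\subset\fg_{\geq0}(Z)$.

Also, $Z$ commutes with $S$ and with the triple. Hence $\langle h,Z\rangle=\langle[e^+,e],Z\rangle=0$ and $\langle S,Z\rangle=|Z|^2\geq0$. Claim \ref{clm move} gives $Z=0$.

Thus the grading is by integers, and $\fg_{>1}=\fg_{\geq2}$. On $\exp(\fg_{\geq2})\subset H$ the character $\theta$ is $\psi\circ e$. Since $\tau_{H,\theta}\neq0$, we conclude that
\begin{equation}\label{eq e in WF}
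e\in\WF(\tau).
\end{equation}

\subsubsection{}

Let $C$ be the connected centralizer of $h$ and $e$. It centralizes the whole triple, it is reductive, and it contains $\bar H$. Every rational cocharacter $Z\in\Lie(C)$ commutes with $S$, fixes $e$ and is orthogonal to $S=h$. So by Claim \ref{clm move}, no non-zero such $Z$ has $\bar\fh\subset\fg_{\geq0}(Z)$. This has two consequences.

First, $\bar H$ is reductive. Otherwise it normalizes a non-trivial unipotent subgroup of $C$, and so lies in a proper parabolic of $C$ by \cite{BoTi}. That parabolic is defined by a non-zero cocharacter of $C_\der\subset G_\der$.

Second, $A_{\bar H}\subset A_G$. Indeed, the component in $\Lie(G_\der)$ of a cocharacter of $A_{\bar H}$ lies in $\Lie(C)$ and centralizes $\bar\fh$, so it is zero.

\subsubsection{}

A Levi subgroup $R$ of $H$ can be conjugated into $G_0$ by an element of $\exp(\fg_{>0})$. This conjugation keeps the pair bad and adapted to $S$, and changes neither $e$ nor $\bar H$. So we may assume that $R=\bar H$ and
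$$\fh=\fr\oplus\fw\oplus\fg_{\geq2},\qquad\fw=\fh\cap\fg_1.$$

An element $a\in A_R\subset A_G$ acts on $\tau$ by a scalar $\omega(a)$. The element $\omega(a)-\theta(a)\in\calO$ kills the non-zero module $\tau_{H,\theta}$, so it is not a unit. Hence $\bar\theta=\omega$ on $A_R$, and $\eta$ vanishes on $\Lie(A_R)$ by \S\ref{sssec twist}. As $R$ is reductive, $\eta|_\fr$ lies in $X^*(R)\otimes F$ and is determined by this restriction. So $\eta(\fr)=0$.

\subsubsection{}

The functional $\eta|_\fw$ is $R$-invariant, so it extends to an $R$-invariant functional on $\fg_1$. The form $e([\cdot,\cdot])$ on $\fg_1$ is $R$-invariant, and it is non-degenerate by the representation theory of $\mathfrak{sl}_2$. Hence there is an $R$-invariant $u\in\fg_1$ with $e([u,y])=\eta(y)$ for all $y\in\fw$.

Consider $e'=e\circ\Ad(\exp u)$. On $\fr$ it vanishes, since $[u,\fr]=0$. On $\fw$ it is $e([u,\cdot])=\eta$. On $\fg_{\geq2}$ it is $e=\eta$. So $e'$ extends $\eta$, and $e'\in\WF(\tau)$ by \eqref{eq e in WF}. The pair $(H,\theta)$ is therefore not bad, which is the desired contradiction. \qed

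\section{A proposition on central divisors}\label{sec central}

In this section we prove the geometric statement used in \S\ref{sec bernstein}, keeping the notation $\Xb$, $D$, $\calN$, $\mu$ and $\zeta$. The argument adapts the methods of \cite{Kn2} and \cite[\S3]{KnKr}.

\subsection{Formulation}

\begin{proposition}\label{prop central}
Let $D$ be central. Then on $T^*\calN$ we have
\begin{equation}\label{eq integral}
\zeta^d+c_1(\mu)\zeta^{d-1}+\dots+c_d(\mu)=0
\end{equation}
for some $d>0$ and some invariant polynomials $c_i\in\bar F[\fg^*]^G$, with $c_i$ homogeneous of degree $i$. If $P_0$ has a dense orbit on $\Xb$, then $G$ has a dense orbit on $\calN$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop central}}

\subsubsection{}

Both statements can be checked on a dense open subset of $\calN$. By Sumihiro's theorem \cite{Su}, we may therefore assume that $\Xb$ is locally closed in the projective space of a representation of $G$.

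Pass to the punctured cone over $\Xb$, and enlarge $G$ by the homotheties. The field of $P_0$-invariant rational functions does not change. The statements for the cone imply the original ones, since covectors on $\calN$ pull back to covectors on which the moment map of the homotheties vanishes. So we may assume that $\Xb$ is quasi-affine.

\subsubsection{}

Filter $\calR=F[\Xb]$ by $\ord_D$. Then $\gr\calR$ is a subring of $F[\calN]$, graded by the action of $\Gm$. Its fraction field is $F(\calN)$, as one sees on an affine open set $\{f\neq0\}$ meeting $D$, with $f\in\calR$. By complete reducibility, each $\gr_n\calR$ lifts $G$-equivariantly to $\calR$.

\subsubsection{}\label{sssec kempf}

Grade $(\gr\calR)^{U_0}$ by pairs $(\chi,n)$, where $\chi$ is the weight of $A_0$ and $n$ is the degree. Let $W$ be a non-zero finite-dimensional $L_0$-stable subspace of bidegree $(\chi,n)$. We claim that the ideal generated by $W$ contains a non-zero $P_0$-eigenvector of bidegree $(m\chi,mn)$, for some $m>0$.

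Write $L_0=M_0A_0$ with $M_0$ connected and anisotropic. The set $\calN(F)$ is Zariski dense, because $D$ is smooth, irreducible and has an $F$-point. So evaluation at some $y\in\calN(F)$ is a non-zero $F$-point of $W^*$. By Kempf's theorem \cite{Ke}, the orbit of an $F$-point in a representation of an anisotropic group is closed. Hence some $M_0$-invariant element of $\mathrm{Sym}^mW$, with $m>0$, does not vanish at $y$. Its image in $\gr\calR$ is the required eigenvector.

\subsubsection{}

Suppose that the bidegrees $(\chi,n)$ and $(\chi,n')$ both occur. By \S\ref{sssec kempf}, after taking powers, we get two $P_0$-eigenvectors with the same character, of degrees $mn$ and $mn'$. Lift them to $\calR$. The ratio of the lifts is $P_0$-invariant, so $n=n'$ because $D$ is central.

The bidegrees which occur form a monoid, since $\gr\calR$ is a domain. Therefore $n=\lambda(\chi)$ for a linear form $\lambda$ on $X^*(A_0)\otimes\bbQ$.

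\subsubsection{}

Over $\bar F$, choose a maximal torus $T\supset A_0$ and a Borel subgroup between $T$ and $P_0$. Let $W_G$ be the Weyl group, $d$ its order, and $\rho$ the half-sum of the positive roots. Regard $\lambda$ as a linear form on $\Lie(T)^*$.

Highest weight vectors are $U_0$-invariant. So the Euler vector field $E$ acts by $\lambda(\chi)$ on the isotypic component of $\gr\calR\otimes\bar F$ of highest weight $\chi$. Consider the polynomial
$$\prod_{w\in W_G}\bigl(x+\lambda(\rho)-\lambda(wy)\bigr),\qquad y\in\Lie(T)^*.$$
It vanishes at $x=\lambda(\chi)$, $y=\chi+\rho$. Its coefficient of $x^{d-i}$ is $W_G$-invariant of degree $\leq i$. By Harish-Chandra's isomorphism, this coefficient corresponds to a central element $z_i$ of the enveloping algebra, of order $\leq i$.

The differential operator $E^d+\sum z_iE^{d-i}$ thus kills $\gr\calR\otimes\bar F$. That ring contains a transcendence basis of the function field and all monomials in it, so the operator is zero. Its symbol of order $d$ is, up to signs, the left side of \eqref{eq integral}.

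\subsubsection{}

Finally, suppose that $P_0$ has a dense orbit on $\Xb$. Then the $P_0$-eigenspaces of $\calR$, and hence those of $\gr\calR$, have dimension at most one.

Let $u\in F(\calN)^G$. The ideal of those $a\in\gr\calR$ with $au\in\gr\calR$ is non-zero and $G$-stable. So it contains a subspace $W$ as in \S\ref{sssec kempf}, and hence a non-zero $P_0$-eigenvector $a$. Then $au$ lies in the same eigenspace, and $u$ is constant. By Rosenlicht's theorem, $G$ has a dense orbit on $\calN$. \qed

\end{document}
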